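\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Remarks}[Lemma]{Remarks}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\dimH}{\dim_H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Halmos}{\ \hfill$\Box$\medskip}

\begin{document}
\title{On the dimensions of unicritical Julia sets.\\
Monotonicity, convexity and the effect of noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hausdorff dimension of a hyperbolic Julia set, deterministic or random, is known to be real-analytic in parameters. We determine the shape of this function along a whole ray of the main hyperbolic component. For $z^2+c$ the dimension is strictly increasing and strictly convex on $0\le c<1/4$, and the same holds for $z^d+c$ up to the parabolic parameter. The reason is that the partition function in Bowen's equation, for maps $z^{d_n}+c_n$ with $c_n\ge0$, is that of a ferromagnet, to which Ginibre's inequality applies. It also follows that replacing each $c_n$ by $|c_n|$ cannot lower the dimension, that independent noise in a non-negative parameter strictly raises it, and that the almost sure dimension is at most the harmonic mean of the deterministic ones. A related argument proves that the dimension of the non-escaping Julia set of $\lambda e^z$ increases with $\lambda\in(0,1/e)$.
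\end{abstract}

\section{Ordering Julia sets by their dimensions}

Fix $0<\rho'<\rho<1$. We call a map $f(z)=z^d+c$, $d\ge2$, {\em admissible} if
\[
 \rho^d+|c|\le\rho' .
\]
A sequence $\FF=(f_n)$, $f_n(z)=z^{d_n}+c_n$, is admissible if its maps are admissible for one pair $(\rho,\rho')$ and $\log d_n=o(n)$. Its Julia set is
\[
 J(\FF)=\partial\,\{z\in\CC: f_n\circ\cdots\circ f_1(z)\to\infty\}.
\]
Two cases should be kept in mind. With $\rho=1/2$ we may take varying degrees and any $c_n$ with $\sup|c_n|<1/4$. For a fixed degree $d$, the choice $\rho=d^{-1/(d-1)}$ allows
\[
 \sup|c_n|<c_d^*=(d-1)\,d^{-d/(d-1)} .
\]
The parameter $c^*_d$ is parabolic and ends the positive ray of the main hyperbolic component. For quadratic maps $c_2^*=1/4$.

We write $\delta_d(c)$ for the Hausdorff dimension of the Julia set of $z^d+c$. If the $c_n$ are independent with law $\nu$ and all degrees equal $d$, we write $\delta_d(\nu)$ for the almost sure dimension of $J(\FF)$. Our principal result is the following.

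\begin{Theorem}\label{main}
Let $d\ge2$ and $0<\kappa<c_d^*$.

I. We have $\delta_d'>0$ on $(0,c_d^*)$ and $(1/\delta_d)''<0$ on $[0,c_d^*)$. In particular, $\delta_d$ is strictly increasing and strictly convex on $[0,c_d^*)$.

II. Let $\FF$ and $\FF'$ be admissible sequences with the same degrees and with $|c'_n|\le c_n$ for all $n$. Then
\[
 \dimH J(\FF')\le\dimH J(\FF).
\]
On the set of all sequences of degree $d$ with $|c_n|\le\kappa$, the dimension has maximum $\delta_d(\kappa)$. It is Lipschitz there for the distance $\sup_n|c_n-c'_n|$, and the best constant is $\delta_d'(\kappa)$.

III. There is $\gamma=\gamma(d,\kappa)>0$ such that for every law $\nu$ on $[0,\kappa]$, of mean $\bar c$ and variance $\sigma^2$,
\begin{equation}\label{sandwich}
 \int\frac{d\nu(c)}{\delta_d(c)}\ \le\ \frac1{\delta_d(\nu)}\ \le\ \frac1{\delta_d(\bar c)}-\gamma\sigma^2 .
\end{equation}
The first inequality also holds for the almost sure dimension of any stationary ergodic sequence of complex parameters for which $|c_n|$ has law $\nu$. Moreover, if $\nu'$ is a law on $[0,\kappa]$ and $\int g\,d\nu\le\int g\,d\nu'$ for all non-decreasing convex $g$, then $\delta_d(\nu)\le\delta_d(\nu')$.
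\end{Theorem}

\begin{Example}\label{example}
Consider the family of \cite[Example 1.2]{Rug08}. There $f_n(z)=z^{N_n+2}+c_n$, the $c_n$ are uniform in the disk $\overline B(a,r)$ with $|a|+r<1/4$, the $N_n$ are Poisson with parameter $\lambda\geq 0$, and all these variables are independent. Rugh proved that the almost sure dimension $\Delta(a,r,\lambda)$ is real-analytic. We show in section \ref{sec example} that it is non-decreasing in $r$, that
\[
 \Delta(a,0,\lambda)\le\Delta(a,r,\lambda)\le\Delta(|a|+r,0,\lambda),
\]
and that $1/\Delta(a,0,\lambda)$ is non-increasing and concave for $a\in[0,1/4)$. For $\lambda=0$ all values lie below $\delta_2(1/4)$, the dimension of the cauliflower.
\end{Example}

Bowen \cite{Bow79} identified the dimension of a conformal repeller with the zero of a pressure function. Ruelle \cite{Rue82} deduced that the dimension of a hyperbolic Julia set is real-analytic in parameters, and found the expansion
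\[
 \delta_d(c)=1+\frac{|c|^2}{4\log d}+o(|c|^2).
\]
Rugh \cite{Rug08} extended Bowen's formula to sequences of maps, and Ruelle's theorem to random sequences and to variations of their law. A general theory of random expanding maps is developed in \cite{MSU11}.

Analyticity does not tell which of two Julia sets has the larger dimension. Most of what is known about this is local. Ruelle's expansion settles the question near $c=0$. At the other end of the ray, Bodart and Zinsmeister \cite{BZ96} proved that $\delta_2$ is continuous from the left at $1/4$, while Douady, Sentenac and Zinsmeister \cite{DSZ97} proved that it is discontinuous from the right. Havard and Zinsmeister \cite{HZ00} showed that $\delta_2'(c)\to+\infty$ as $c\uparrow1/4$, so $\delta_2$ increases near that point. There are related results near $-3/4$ \cite{Jak11} and near $-2$ \cite{DGM26}. The computations in \cite{BZ96,McM98} indicate that $\delta_2$ increases on all of $[0,1/4]$, but we know of no earlier proof of this or of convexity. Ransford's theorem \cite{Ran93} that $1/\delta_d$ is superharmonic is global, but it compares only averages over circles.

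The difficulty is that the multipliers of periodic orbits do not move together. As $c$ leaves $0$ some grow and others shrink, and in the dimension their contributions cancel to first order. So the partition function cannot be compared orbit by orbit.

In Part I we compare it frequency by frequency instead. Part II draws the consequences for random sequences. The argument has three steps.
\begin{itemize}
\item[(1)] We parametrize preimages by their external angle $\theta$. The partition function becomes an integral of $\exp(t\sum_m J_m\cos m\theta)$, where each $J_m$ is a power series in the $c_n$ with non-negative coefficients.
\item[(2)] This is the partition function of a ferromagnetic plane rotator. Ginibre's inequality \cite{Gin70}, in the form due to Messager, Miracle-Sol\'e and Pfister \cite{MMP78}, gives a sign to every first and second partial derivative of the reciprocal of the finite-time dimension.
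\item[(3)] These signs survive the limit, and they allow us to compare probability laws one coordinate at a time.
\end{itemize}
Writing the pressure as an integral mean of the exterior conformal map is a standard device, see \cite{CJ92}, and the sign pattern of the coefficients is elementary. As far as we know, the use of correlation inequalities to control the dimension is new. Appendix \ref{app} treats the exponential family by a variant of step (1).

The method requires non-negative couplings, and it falls short of describing the whole hyperbolic component. We do not determine the sign of $\delta_2'$ on $(-3/4,0)$, nor whether $0$ is the only critical point of $\delta_2$ in the main cardioid. For odd $d$ we have $\delta_d(-c)=\delta_d(c)$, so there Theorem \ref{main} covers the entire real section.

\section{Part I: Bowen's equation and a ferromagnet on the circle}

\subsection{Finite-time dimensions}

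Choose $\rho_1\in(\rho',\rho)$ and set
\[
 U=\{\rho_1<|z|<3\},\qquad K=\{\rho\le|z|\le2\}.
\]
An admissible map $f$ has no critical value in $U$ and satisfies $f^{-1}U\subset K$. It therefore belongs to the class $\mathcal E(K,U)$ of \cite{Rug08}, and $|f'|\le 3d/\rho$ on $f^{-1}K$. Its inverse branches contract the hyperbolic metric of $U$ uniformly, and on $K$ that metric is comparable to the Euclidean one. Hence there are $C_0\geq 1$ and $\beta>1$, depending only on $\rho$ and $\rho'$, such that
\begin{equation}\label{expansion}
 |(f_k\circ\cdots\circ f_{j+1})'(z)|\ge C_0^{-1}\beta^{k-j}
 \qquad\mbox{if }\ f_k\circ\cdots\circ f_{j+1}(z)\in K .
\end{equation}
Write $F_n=f_n\circ\cdots\circ f_1$, $D_n=d_1\cdots d_n$, $D_0=1$, and
\[
 Z_n(t)=\int_0^{2\pi}\sum_{F_n(z)=e^{i\varphi}}|F_n'(z)|^{-t}\ \frac{d\varphi}{2\pi}.
\]
From now on $n$ is so large that $\beta^{n/2}\ge C_0$. Then
\begin{equation}\label{slope}
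 Z_n(0)=D_n,\qquad \frac{d}{dt}\log Z_n(t)\le-\frac n2\log\beta .
\end{equation}
So the equation $Z_n(t)=1$ has a unique root $s_n$, which we call the finite-time dimension. We use Rugh's version of Bowen's formula in the following form.

\begin{Theorem}\mbox{\rm\bf [Bowen's formula]} \cite{Rug08}\label{bowen}
For an admissible sequence,
\[
 \dimH J(\FF)=\liminf_n s_n .
\]
Suppose that $(d_n,c_n)$ is stationary and ergodic, that all maps are admissible for a fixed pair $(\rho,\rho')$, and that $\EE\log d_1<\infty$. Then $s_n$ converges almost surely to a constant, which is the Hausdorff and box dimension of $J(\FF)$.
\end{Theorem}

In \cite{Rug08} the result is phrased with the critical exponents of a lower and an upper pressure. These may be computed from either the infimum or the supremum, over base points in $K$, of the sum over preimages. Up to bounded factors $Z_n$ lies between the two. By (\ref{slope}) the critical exponents are then $\liminf s_n$ and $\limsup s_n$. A constant sequence is stationary, so in that case $s_n\to\delta_d(c)$.

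\subsection{A positive expansion}

Fix $n$ and the degrees $d_1,\ldots,d_n$. The admissible parameters form the polydisk
\[
 \PP=\{c\in\CC^n:|c_k|\le\rho'-\rho^{d_k}\}.
\]
Let $\PP_+$ consist of those with all $c_k\ge0$, and write $\partial_k=\partial/\partial c_k$.

\begin{Lemma}{\bf [Positivity]}\label{positivity}
There is a power series $H(c,x)=\sum_{m\ge1}J_m(c)x^m$ in $c_1,\ldots,c_n,x$, with non-negative coefficients, such that
\begin{equation}\label{ferro}
 Z_n(t)=D_n^{1-t}\int_0^{2\pi}\exp\big(t\re H(c,e^{i\theta})\big)\,\frac{d\theta}{2\pi},\qquad c\in\PP .
\end{equation}
It converges absolutely for $|x|\le1$ and $c$ in a neighborhood of $\PP$. On $\PP_+$ we have $\partial_kJ_{D_k}\ge1/2$.
\end{Lemma}

\noindent Proof: Set $G_n=0$ and, going downwards in $k$,
\begin{equation}\label{recursion}
 G_{k-1}=\frac1{d_k}\Big(G_k-\log\big(1-c_kx^{D_k}e^{G_k}\big)\Big).
\end{equation}
The series of $e^y$ and of $-\log(1-y)$ have non-negative coefficients, so each $G_k$ has too. Also $G_{k-1}$ vanishes at $x=0$ and involves $x$ only through $x^{D_k}$.

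To check convergence, evaluate at $x=1$ and $c_k=\rho-\rho^{d_k}$. The numbers $y_k=e^{-G_k}$ satisfy $y_n=1$ and $y_{k-1}=(y_k-c_k)^{1/d_k}$. If $y_k\ge\rho$ then $c_k/y_k<1$, so the logarithmic series converges, and $y_{k-1}\ge\rho$. By induction all the series converge at this point. They therefore converge absolutely for $|x|\le1$ and $|c_k|\le\rho-\rho^{d_k}$, which includes a neighborhood of $\PP$.

For $|x|=1$ put
\begin{equation}\label{orbit}
 z_k=x^{-D_k}e^{-G_k}.
\end{equation}
Then (\ref{recursion}) says that $z_{k-1}^{d_k}=z_k-c_k$. Thus $z_0,\ldots,z_n$ is an orbit ending at $z_n=x^{-D_n}$. If $x^{D_k}$ is kept fixed and $x^{D_{k-1}}$ runs through its $d_k$ possible values, then $z_{k-1}$ runs through all preimages of $z_k$. So the $D_n$ solutions of $x^{-D_n}=e^{i\varphi}$ label the points of $F_n^{-1}(e^{i\varphi})$ bijectively. Finally,
\[
 |F_n'(z_0)|=\prod_{k=1}^n d_k|z_{k-1}|^{d_k-1}=D_ne^{-\re H},
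 \qquad H=\sum_{k=1}^n(d_k-1)G_{k-1}.
\]
This proves (\ref{ferro}). The monomial $c_kx^{D_k}$ occurs in $H$ with a coefficient of at least $(d_k-1)/d_k\ge1/2$. \Halmos

\subsection{Correlation inequalities}

For a summable complex sequence $A=(A_m)_{m\ge1}$ set
\[
 E_A(\theta)=\re\sum_mA_me^{im\theta},\qquad
 I(A)=\int_0^{2\pi}e^{E_A}\,\frac{d\theta}{2\pi}.
\]
Let $\av{\cdot}_A$ be the average for the probability density $e^{E_A}/I(A)$. The next lemma is the inequality of \cite{Gin70,MMP78} for a single rotator. We include its short proof.

\begin{Lemma}{\bf [Correlation inequality]}\label{ginibre}
If $|B_l|\le A_l$ for all $l$, then
\[
 |\av{e^{im\theta}}_B|\le\av{\cos m\theta}_A\quad(m\ge1),\qquad I(B)\le I(A).
\]
In particular, for $A\ge0$ the functions $\cos m\theta$ have non-negative means and non-negative covariances.
\end{Lemma}

\noindent Proof: Write $B_l=|B_l|e^{i\alpha_l}$ and let $\alpha$ be real. The difference $\av{\cos m\theta}_A-\av{\cos(m\theta+\alpha)}_B$ is a positive multiple of
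\begin{equation}\label{double}
 \iint\big(\cos m\theta-\cos(m\theta'+\alpha)\big)\,e^{E_A(\theta)+E_B(\theta')}\,d\theta\,d\theta' .
\end{equation}
The substitution $\theta=\phi-\psi$, $\theta'=\phi+\psi$ preserves Haar measure on the torus. For every $l$ and every real $\omega$,
\begin{align*}
 \cos l\theta+\cos(l\theta'+\omega)&=2\cos(l\phi+\omega/2)\cos(l\psi+\omega/2),\\
 \cos l\theta-\cos(l\theta'+\omega)&=2\sin(l\phi+\omega/2)\sin(l\psi+\omega/2).
\end{align*}
The $l$-th term of the exponent in (\ref{double}) is a combination of these two expressions, taken at $\omega=\alpha_l$, with the non-negative coefficients $(A_l\pm|B_l|)/2$. Expanding the exponential writes the integrand as an absolutely and uniformly convergent sum of products $g(\phi)g(\psi)$, with $g$ real and with non-negative coefficients. Each product integrates to a square, so (\ref{double}) is non-negative. Since $\alpha$ is arbitrary, the first inequality follows. It gives in turn
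\[
 \log I(B)=\int_0^1\av{E_B}_{rB}\,dr\le\int_0^1\av{E_A}_{rA}\,dr=\log I(A).
\]
For $A\geq0$ the first inequality shows that $\av{\cos m\theta}_A$ is non-negative and non-decreasing in $A_l$. Its derivative with respect to $A_l$ is the covariance of $\cos m\theta$ and $\cos l\theta$. \Halmos

\section{Derivatives of the finite-time dimension}

We keep $n$ and the degrees fixed and write
\[
 s=s_n(c),\qquad u=1/s,\qquad L=\log D_n,\qquad A_m(c)=s(c)J_m(c),
\]
and $\av{\cdot}_c=\av{\cdot}_{A(c)}$. By (\ref{ferro}), the equation defining $s$ reads
\begin{equation}\label{bowen eq}
 \log I(A(c))=(s-1)L .
\end{equation}
Jensen's inequality gives $I\ge1$, so $0<u\le1$. Put
\[
 \chi(c)=L-\av{\re H}_c=\av{\log|F_n'(z_0)|}_c>0 .
\]
By the implicit function theorem $s$ is real-analytic near $\PP$. The series for $H$ may be differentiated term by term there. Differentiating (\ref{bowen eq}) shows that, when $c_k$ moves with velocity $b\in\CC$, the derivative of $s$ is
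\begin{equation}\label{derivative}
 \frac{s}{\chi}\,\av{\re(b\,\partial_kH)}_c .
\end{equation}
We denote by $\nabla_k$ the real gradient in the plane of the variable $c_k$. On $\PP_+$ all derivatives $\partial_k$ are taken along the real axis.

\begin{Proposition}{\bf [Domination]}\label{domination}
Let $c\in\PP_+$ and $|c'_k|\le c_k$ for all $k$. Then
\[
 s(c')\le s(c),\qquad |\nabla_ks(c')|\le\partial_ks(c).
\]
\end{Proposition}

\noindent Proof: The coefficients of $J_m$ are non-negative, so
\[
 |J_m(c')|\le J_m(c),\qquad |\partial_kJ_m(c')|\le\partial_kJ_m(c).
\]
By (\ref{ferro}) and Lemma \ref{ginibre}, the value of $Z_n(t)$ at $c'$ is at most its value at $c$, for each $t\ge0$. Hence $s(c')\le s(c)$, and consequently $|A_m(c')|\le A_m(c)$. Applying Lemma \ref{ginibre} to these two sequences we get, for $|b|=1$,
\[
 |\av{\re(b\,\partial_kH)}_{c'}|\le\av{\re\partial_kH}_c,\qquad
 \av{\re H}_{c'}\le\av{\re H}_c .
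\]
The second inequality says that $\chi(c')\ge\chi(c)$. Now use (\ref{derivative}). \Halmos

For strict inequalities in the limit we need to know that the angle does not freeze at any scale.

\begin{Lemma}{\bf [Fluctuation]}\label{fluctuation}
Suppose that all degrees equal $d$. There is $v=v(d,\rho,\rho')>0$ such that $\Var_c(\cos D_k\theta)\ge v$ for $c\in\PP_+$ and $1\le k<n$.
\end{Lemma}

\noindent Proof: Let $m=D_k$ and $\tau=2\pi/(dm)$. Replacing $\theta$ by $\theta+\tau$ does not change $G_j$ for $j\ge k$. By (\ref{orbit}) it does not change $z_j$ for $j>k$, and it rotates $z_k$ by the angle $-2\pi/d$.

Keep $G_k$ fixed, let $x$ run along the arc from $e^{i\theta}$ to $e^{i(\theta+\tau)}$, and define the $G_j$ and $z_j$ with $j<k$ by (\ref{recursion}) and (\ref{orbit}). This is legitimate because $|c_j|<\rho\le|z_j|$ at each step. The point $z_k$ describes a circular arc in $K$ of length at most $2\pi$, and the $z_j$ describe lifts of that arc. By (\ref{expansion}) the $j$-th lift has length at most $2\pi C_0\beta^{j-k}$. Since
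\[
 \re H=-(d-1)\sum_{j<n}\log|z_j|
\]
and $|z_j|\ge\rho$, the shift by $\tau$ changes $\re H$ by a bounded amount. By (\ref{slope}), $s\le2\log d/\log\beta$. So the shift changes the density of $\av{\cdot}_c$ by a bounded factor. It follows that, for every real $a$,
\[
 \sum_{j=0}^{d-1}\big\langle(\cos(m\theta+2\pi j/d)-a)^2\big\rangle_c\le C\,\big\langle(\cos m\theta-a)^2\big\rangle_c ,
\]
with $C=C(d,\rho,\rho')$. For $d\ge3$ the left hand side equals $d/2+da^2$. For $d=2$ it equals $1+\av{\cos2m\theta}_c+2a^2$, which is at least $1$ by Lemma \ref{ginibre}. Take $a=\av{\cos m\theta}_c$ and $v=1/C$. \Halmos

\begin{Proposition}{\bf [Concavity]}\label{concavity}
On $\PP_+$ we have, for all $j$ and $k$,
\[
 \partial_ku\le0,\qquad\partial_j\partial_ku\le0 .
\]
If all degrees equal $d$, then $\partial_k^2u\le-\gamma_0/n$ for $k<n$, where $\gamma_0=v/(4\log d)$.
\end{Proposition}

\noindent Proof: By (\ref{derivative}),
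\[
 -\partial_ku=\frac{N_k}{h},\qquad N_k=\sum_m\partial_kJ_m\,\av{\cos m\theta}_c,\qquad h=s\chi>0 .
\]
By Proposition \ref{domination}, every $A_m=sJ_m$ is non-decreasing in every variable. By Lemma \ref{ginibre} the same is then true of the non-negative numbers $\av{\cos m\theta}_c$. Therefore $N_k\ge0$ and $\partial_jN_k\ge0$.

To treat the denominator, use (\ref{bowen eq}) to write
\begin{equation}\label{entropy}
 h=L-\big(\av{E_A}_A-\log I(A)\big),\qquad A=A(c).
\end{equation}
When we differentiate, the terms containing $\partial_jA_m$ explicitly cancel, leaving
\[
 \partial_jh=-\sum_mA_m\,\partial_j\av{\cos m\theta}_c\le0 .
\]
Thus $N_k/h$ is non-decreasing in every variable, which is the first claim.

For the second, note that $h\le h(0)=L=n\log d$. Let $m=D_k$. By Lemma \ref{positivity} both $\partial_kJ_m$ and $\partial_kA_m$ are at least $1/2$. All terms in the derivative of $N_k$ are non-negative. Keeping only one of them we find
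\[
 \partial_kN_k\ge\partial_kJ_m\cdot\partial_kA_m\cdot\Var_c(\cos m\theta)\ge v/4 .
\]
Hence $-\partial_k^2u\ge\partial_kN_k/h\ge\gamma_0/n$. \Halmos

\begin{Remarks}
The function $e^H$ is the derivative of the conformal map $\zeta\mapsto F_n^{-1}(\zeta^{D_n})$ at $\zeta=1/x$. So Lemmas \ref{positivity} and \ref{ginibre} also order the integral means of this derivative, for every exponent $t\ge0$. The quantities $\chi$ and $h$ are the finite-time Lyapunov exponent and entropy of the equilibrium state.
\end{Remarks}

\section{Part II: Random Julia sets and comparison of laws}

We now write $u_n$ for the function $u$ at time $n$. Since $0<u_n\le1$, Theorem \ref{bowen} and bounded convergence give, for a stationary ergodic sequence as in that theorem,
\begin{equation}\label{mean}
 \frac1{\dimH J(\FF)}=\lim_n\EE\,u_n\qquad\mbox{almost surely.}
\end{equation}
To compare two laws it is therefore enough to compare the expectations of $u_n$. We use three lemmas for this. In the first two, all degrees equal $d$ and $[0,\kappa]^n\subset\PP_+$. We write $r\mathbf 1=(r,\ldots,r)$.

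\begin{Lemma}{\bf [Independent parameters]}\label{independent}
Let $\nu$ be a law on $[0,\kappa]$ of mean $\bar c$ and variance $\sigma^2$. Then
\[
 \int u_n\,d\nu^{\otimes n}\le u_n(\bar c\,\mathbf 1)-\frac{n-1}{2n}\,\gamma_0\sigma^2 .
\]
If $\nu'$ is a law on $[0,\kappa]$ and $\int g\,d\nu\le\int g\,d\nu'$ for all non-decreasing convex $g$, then
\[
 \int u_n\,d\nu'^{\otimes n}\le\int u_n\,d\nu^{\otimes n}.
\]
\end{Lemma}

\noindent Proof: Change the law of one coordinate at a time. By Proposition \ref{concavity}, $-u_n$ is non-decreasing and convex in each coordinate, which gives the second claim. For $k<n$ the function $u_n+\gamma_0c_k^2/(2n)$ is concave in $c_k$. So replacing $c_k$ by its mean raises the integral by at least $\gamma_0\sigma^2/(2n)$. The replacement of $c_n$ does not lower it. \Halmos

The next lemma is a case of Lorentz's rearrangement inequality \cite{Lor53}. It needs no independence.

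\begin{Lemma}{\bf [Rearrangement]}\label{rearrangement}
Let $c$ be a random vector in $\CC^n$ such that each $|c_k|$ has the same law $\nu$ on $[0,\kappa]$. Then
\[
 \EE\,u_n(c)\ge\int u_n(r\mathbf 1)\,d\nu(r).
\]
\end{Lemma}

\noindent Proof: Put $b_k=|c_k|$. Then $u_n(c)\ge u_n(b)$ by Proposition \ref{domination}. Join $0$ to $b$ by the path $r\mapsto b\wedge r\mathbf 1$, the minimum being taken in each coordinate. Since $\partial_ku_n$ is non-increasing in every variable,
\[
 u_n(b)-u_n(0)=\sum_k\int_0^{b_k}\partial_ku_n(b\wedge r\mathbf 1)\,dr
 \ \ge\ \sum_k\int_0^{b_k}\partial_ku_n(r\mathbf 1)\,dr .
\]
The expectation of the right hand side is
\[
 \int_0^\kappa\nu((r,\kappa])\,\frac{d}{dr}u_n(r\mathbf 1)\,dr=\int u_n(r\mathbf 1)\,d\nu(r)-u_n(0).
\]
\Halmos

The last lemma holds for arbitrary degrees. Its proof is Ransford's argument \cite{Ran93} at finite time.

\begin{Lemma}{\bf [Superharmonicity]}\label{superharmonic}
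In the interior of $\PP$, the function $u_n$ is superharmonic in each variable.
\end{Lemma}

\noindent Proof: Fix $c^0$ and let $p$ be the density of $\av{\cdot}_{c^0}$. For any $c$, Jensen's inequality gives
\[
 \log I(A(c))\ge s(c)\,\av{\re H(c,\cdot)}_{c^0}-\av{\log p}_{c^0},
\]
with equality at $c=c^0$. Formula (\ref{entropy}) holds throughout $\PP$ and says that $L-\av{\log p}_{c^0}=h(c^0)>0$. Together with (\ref{bowen eq}) this yields
\[
 u_n(c)\le\frac{L-\av{\re H(c,\cdot)}_{c^0}}{h(c^0)},
\]
again with equality at $c^0$. The right hand side is harmonic in each variable, so $u_n$ satisfies the super-mean value inequality at $c^0$. \Halmos

\section{Proof of Theorem \ref{main}}

Choose $\kappa<\kappa'<c_d^*$. For sequences of degree $d$ take $\rho=d^{-1/(d-1)}$ and $\rho'=\rho^d+\kappa'$, so that $\PP_+=[0,\kappa']^n$.

\medskip
{\em Statement I.} By Proposition \ref{concavity}, the function $r\mapsto u_n(r\mathbf 1)$ is non-increasing on $[0,\kappa']$, and
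\[
 \frac{d^2}{dr^2}\,u_n(r\mathbf 1)=\sum_{j,k}\partial_j\partial_ku_n(r\mathbf 1)\le-\frac{n-1}{n}\,\gamma_0 .
\]
It converges pointwise to $1/\delta_d$. Hence $1/\delta_d$ is non-increasing and $1/\delta_d(r)+\gamma_0r^2/2$ is concave. As $\delta_d$ is real-analytic \cite{Rue82}, we obtain on $[0,\kappa]$
\[
 (1/\delta_d)''\le-\gamma_0,\qquad (1/\delta_d)'(r)\le-\gamma_0r .
\]
So $\delta_d'(r)>0$ for $r>0$, and
\[
 \delta_d''=2(\delta_d')^2/\delta_d-\delta_d^2\,(1/\delta_d)''>0 .
\]
The number $\kappa<c_d^*$ was arbitrary, so statement I follows.

\medskip
{\em Statement II.} A pair $(\rho,\rho')$ which makes $\FF$ admissible also serves for $\FF'$. Proposition \ref{domination} gives $s_n(c')\le s_n(c)$ for all large $n$, and Theorem \ref{bowen} gives the inequality between the dimensions. Comparison with the constant sequence $\kappa$ identifies the maximum.

Now let $c$ and $c'$ be two sequences of degree $d$ bounded by $\kappa$, at distance $\varepsilon$ from each other. Put $w_n(r)=s_n(r\mathbf 1)$. Integrating the gradient bound of Proposition \ref{domination} along the segment from $c$ to $c'$ we get
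\[
 |s_n(c)-s_n(c')|\le\varepsilon\sum_k\partial_ks_n(\kappa\mathbf 1)=\varepsilon\,w_n'(\kappa).
\]
Each $w_n$ is convex on $[0,\kappa']$, being the reciprocal of a positive concave function. The $w_n$ converge to $\delta_d$, which is differentiable at the interior point $\kappa$. Therefore $w_n'(\kappa)\to\delta_d'(\kappa)$, and Theorem \ref{bowen} gives the Lipschitz bound. Constant sequences close to $\kappa$ show that the constant cannot be improved.

\medskip
{\em Statement III.} Let $n\to\infty$ in Lemmas \ref{independent} and \ref{rearrangement}, using (\ref{mean}) and the bounded convergence $u_n(r\mathbf 1)\to1/\delta_d(r)$. Lemma \ref{rearrangement} gives the first inequality in (\ref{sandwich}), for every stationary ergodic sequence in which $|c_n|$ has law $\nu$. Lemma \ref{independent} gives the second, with $\gamma=\gamma_0/2$, and also the comparison of $\nu$ with $\nu'$. \Halmos

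\section{Proof of Example \ref{example}}\label{sec example}

Take $\rho=1/2$, and choose $\rho'<1/2$ so that $\rho'-1/4$ exceeds the moduli of all parameters under consideration. Every map is then admissible, whatever its degree. Since $\EE\log(N_1+2)<\infty$, formula (\ref{mean}) applies. The degrees are independent of the parameters, so we may first condition on them.

The mean of a superharmonic function over $\overline B(a,r)$ is non-increasing in $r$. Applying this and Lemma \ref{superharmonic} to one coordinate at a time, we see that $\EE\,u_n$ is non-increasing in $r$. Thus $\Delta(a,r,\lambda)$ is non-decreasing in $r$, and in particular it is at least $\Delta(a,0,\lambda)$.

Since $|c_k|\le|a|+r$, Proposition \ref{domination} gives $u_n(c)\ge u_n((|a|+r)\mathbf 1)$. This is the upper bound. By Proposition \ref{concavity}, $a\mapsto u_n(a\mathbf 1)$ is non-increasing and concave for $a\geq0$. Both properties pass to the expectation over the degrees and to the limit.

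For $\lambda=0$ the upper bound is $\delta_2(|a|+r)$. It is smaller than $\delta_2(1/4)$ by Theorem \ref{main} and the continuity of $\delta_2$ from the left at $1/4$ \cite{BZ96}. \Halmos

\appendix
\section{The exponential family}\label{app}

For $0<\lambda<1/e$ let $\eta(\lambda)$ be the Hausdorff dimension of the set of points in the Julia set of $\lambda e^z$ whose orbits do not tend to infinity. Urba\'nski and Zdunik \cite{UZ04} proved that $\eta$ is real-analytic. Its derivative near $1/e$ is studied in \cite{HUZ10}.

\begin{Theorem}
The function $\eta$ is strictly increasing on $(0,1/e)$.
\end{Theorem}

The degree is now infinite and there is no external angle. In its place we use a cone of functions of the two variables $w$ and $\bar w$, in the spirit of the mirror embedding of \cite{Rug08}.

\medskip
\noindent Proof: Put $a=-\log\lambda>1$. For $t>1$ and bounded $2\pi i$-periodic functions on the half-plane $\re w\ge1$ set
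\[
 L_{t,a}\phi(w)=\sum_{k\in\ZZ}|w+2\pi ik|^{-t}\,\phi\big(a+\log(w+2\pi ik)\big).
\]
This is the transfer operator of the map induced on the cylinder $\CC/2\pi i\ZZ$. By \cite{UZ04}, for $w$ in the Julia set the limit
\[
 P(t,a)=\lim_n\frac1n\log L_{t,a}^n\mathbf 1(w)
\]
exists, is finite and is independent of $w$. It is strictly decreasing in $t$, and its zero is $\eta(\lambda)>1$. The inverse branches are univalent on $\re w>q$, where $q<1$ is the attracting fixed point. By Koebe's theorem we may therefore take $w=1$.

Let $S=\{(\sigma,\sigma')\in[0,\infty)^2:\sigma-\sigma'\in\ZZ\}$. Consider the functions
\begin{equation}\label{cone}
 \phi(w)=\int_Se^{-\sigma w-\sigma'\bar w}\,d\mu(\sigma,\sigma'),\qquad\mu\ge0,\quad\phi(1)<\infty .
\end{equation}
The constant $\mathbf 1$ corresponds to the unit mass at the origin. For $\phi$ as in (\ref{cone}) and $\re y\ge1$,
\begin{equation}\label{pull}
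 |y|^{-t}\phi(a+\log y)=\int_Se^{-a(\sigma+\sigma')}\,y^{-\sigma-t/2}\,\bar y^{\,-\sigma'-t/2}\,d\mu .
\end{equation}
For $p>0$ we have $y^{-p}=\Gamma(p)^{-1}\int_0^\infty\xi^{p-1}e^{-\xi y}\,d\xi$. So for $p,p'>1/2$, Poisson summation gives
\[
 \sum_{k\in\ZZ}(w+2\pi ik)^{-p}(\bar w-2\pi ik)^{-p'}
 =\sum_{j\in\ZZ}\int_{\max(0,-j)}^\infty
 \frac{(\xi+j)^{p-1}\xi^{p'-1}}{\Gamma(p)\Gamma(p')}\,e^{-(\xi+j)w-\xi\bar w}\,d\xi .
\]
Both sides converge absolutely. The right hand side is of the form (\ref{cone}). When $p,p'\ge t/2$, its value at $w=1$ is at most $\sum_k|1+2\pi ik|^{-t}$. We may thus sum (\ref{pull}) over $y=w+2\pi ik$ under the integral sign.

It follows that $L_{t,a}$ preserves the class (\ref{cone}). It acts on $\mu$ by multiplying by $e^{-a(\sigma+\sigma')}$ and then applying a positive kernel that does not depend on $a$. Iterating, we obtain
\[
 L^n_{t,a}\mathbf 1(1)=\int_{[0,\infty)}e^{-a\tau}\,dM_{n,t}(\tau)
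\]
for a positive measure $M_{n,t}$ independent of $a$. By H\"older's inequality the logarithm of this integral is convex in $a$. Hence $P(t,\cdot)$ is convex on $(1,\infty)$.

All preimages lie in $\re w\ge a$, where $L_{t,a}\mathbf 1\le C_t\,a^{1-t}$. So $P(t,a)\to-\infty$ as $a\to\infty$. A finite convex function with this limit is strictly decreasing. Since $P$ is also strictly decreasing in $t$, its zero decreases strictly with $a$, that is, it increases strictly with $\lambda$. \Halmos

\end{document}
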